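\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\def\db#1{\mathbf{D}^b({#1})}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\LL{{\mathbb L}}
\def\kk{{\mathsf k}}
\def\bR{{\mathbf R}}
\def\wt{\widetilde}
\def\Mg{\operatorname{M}}
\def\Hom{\operatorname{Hom}}
\def\Corr{\operatorname{Corr}}
\def\Var{\operatorname{Var}}
\def\At{\operatorname{At}}
\def\Gr{\operatorname{Gr}}

\title[]{Motives of minimal fibrations and their generic fibres.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

Derived equivalent smooth projective varieties have the same rational motive if Tate twists are disregarded. Orlov proved this in \cite{Or} and conjectured that the twists can be put back, so that $\db{X}\simeq\db{Y}$ implies $\Mg(X)_{\QQ}\cong\Mg(Y)_{\QQ}$. The conjecture holds for surfaces (see \cite{FV}). The equality of Hodge numbers is known in small dimension \cite{PS, Ab1} and for symplectic varieties \cite{Ta, Ab2}, but the recipe for the isomorphism proposed in \cite{Or} fails from dimension three on \cite{MTY}. The main open case is that of Calabi--Yau varieties and their fibrations. For a fibration there is a second difficulty besides the twists, namely the degenerate fibres.

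Many equivalences between Calabi--Yau varieties are accompanied by a relation in the Grothendieck ring. Suppose that such a relation is known only for the generic fibres of two fibrations, and only up to twists. What follows for the total spaces? We prove that, in any dimension, both difficulties disappear when the canonical classes are relatively nef. The total spaces then have isomorphic homological motives, and hence equal Hodge numbers (Theorem \ref{T1}). Their fibres over every point of the base have equal Betti numbers (Theorem \ref{T2}). Nothing else is assumed about the degenerate fibres. We do not prove Orlov's conjecture in general. For varieties with semiample canonical or anticanonical class we deduce its homological form from a relation between the generic fibres, and we check that relation for two standard constructions of dual Calabi--Yau varieties.

Let $K_0(\Var_{\kk})$ be the Grothendieck ring of varieties over a field $\kk$, and let $\LL$ be the class of the affine line. We write $x\equiv y$ if $x-y$ is divisible by $\LL-1$. This is the cut-and-paste counterpart of an isomorphism up to Tate twists (cf.\ \cite{BLL}). It is implied by L-equivalence $\LL^m(x-y)=0$ in the sense of \cite{KS}, and it is much weaker: $[\PP^3]\equiv[\PP^1\times\PP^1]$.

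Fix an integral complex projective variety $S$ of dimension $s\ge0$, an ample class $h$ on it, and put $\kk=\CC(S)$. An \emph{$S$-variety} will mean a connected smooth complex projective variety $V$ with a morphism to $S$. Its generic fibre is $V_\eta$. We call $V$ \emph{minimal} if the morphism is surjective and $K_V\cdot C\ge0$ for every curve $C$ in a fibre. Cohomology has complex coefficients unless others are shown. Denote by
$$
\Corr(V,W)\subset\Hom(H^*(V),H^*(W))
$$
the span of the maps induced by subvarieties of $V\times_SW$ of all dimensions. These spaces are graded and closed under composition. They contain pull-backs and push-forwards along $S$-morphisms, and products with algebraic classes. Their elements commute with multiplication by $h$ and send the span $A(V)\subset H^*(V)$ of the algebraic classes to $A(W)$.

Our tools are Iritani's blow-up formula for quantum cohomology \cite{Ir1, Ir2} and the atoms of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}. These authors used atoms to reprove the theorem of Batyrev \cite{Ba} and Kontsevich on birational Calabi--Yau varieties. The idea of recovering Hodge numbers from an atom is theirs, and for Hodge numbers of Calabi--Yau varieties over $S=\mathrm{pt}$ our Theorem \ref{T1} is a short step from their work. The main new point is the use of the base. The atoms on which $h^s$ acts non-trivially depend only on the generic fibre, and yet for a minimal $S$-variety a single such atom carries the whole cohomology, including that of the degenerate fibres. We also keep track of algebraic cycles throughout.

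Let $V$ be an $S$-variety. Choose a homogeneous basis $\phi_0=1,\phi_1,\dots$ of $A(V)$, with $\phi_i\in H^{2d_i}(V)$. For each $i$ with $d_i\ne1$ introduce a variable $t_i$ of degree $1-d_i$. For each numerical class $\beta$ of an effective $1$-cycle with $h\cdot\beta=0$ introduce a monomial $Q^\beta$ of degree $c_1(V)\cdot\beta$. Consider finite sums of homogeneous formal series in the $Q^\beta$ and the $t_i$ with $d_i\ge2$, and let $R_V$ be the ring of polynomials in $t_0$ with such coefficients. In an element of $R_V$ the coefficient of each $Q^\beta$ is a polynomial in the $t_i$. Comparing lowest terms with respect to an ample class on $V$ shows that $R_V$ is a domain. Let $F_V$ be an algebraic closure of its fraction field.

Put $t=\sum t_i\phi_i$ and $e=c_1(V)+\sum(1-d_i)t_i\phi_i$. Define an operator $E_V$ on $H^*(V)\otimes R_V$ by genus zero Gromov--Witten invariants:
$$
\int_V E_V(\alpha)\cup\gamma=\sum_{h\cdot\beta=0}\ \sum_{m\ge0}\frac{Q^\beta}{m!}\,
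\langle e,\alpha,\gamma,t,\dots,t\rangle_{0,m+3,\beta}.
$$
This is quantum multiplication by the Euler field, with only vertical curves counted. By the string equation, $E_V-t_0$ does not involve $t_0$. The coefficient of a monomial of degree $d$ maps $H^j$ to $H^{j+2(1-d)}$. All the coefficients lie in $\Corr(V,V)$, because the virtual classes and the $\phi_i$ are algebraic, and a connected curve with $h\cdot\beta=0$ lies in one fibre. Let $\mu_V$ act on $H^j(V)$ as $(j-\dim V)/2$, and put
$$
\nabla_V=z\partial_z-z^{-1}E_V+\mu_V.
$$
If $F_V$ and $F_W$ are embedded over $\CC$ in a field $F$, a series $\Psi\in\Hom(H^*(V),H^*(W))\otimes F[[z]]$ will be called \emph{flat} when it intertwines these connections, that is, when
\begin{equation}\label{flat}
z\partial_z\Psi+\mu_W\Psi-\Psi\mu_V=z^{-1}(E_W\Psi-\Psi E_V).
\end{equation}

By the formal splitting lemma \cite[\S11]{Wa}, the identity of $H^*(V)\otimes F_V[[z]]$ is a sum of orthogonal flat projectors $P_u$, indexed by the eigenvalues $u$ of $E_V$, whose values at $z=0$ are the spectral projectors of $E_V$. If $\Psi$ is flat and $u\ne v$, then $P_v\Psi P_u=0$. Indeed, its lowest coefficient in $z$ would intertwine two operators with no common eigenvalue. In particular the $P_u$ are unique.

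The projector $P_u=\sum p_mz^m$ has coefficients in the algebra $\mathcal C=\Corr(V,V)\otimes F_V$. For $p_0$ this is clear, as it is a polynomial in $E_V$. Flatness and idempotency give
$$
[E_V,p_{m+1}]=mp_m+[\mu_V,p_m],\qquad
p_0p_{m+1}+p_{m+1}p_0-p_{m+1}=-\sum_{i=1}^{m}p_ip_{m+1-i}.
$$
Since $\mathcal C$ is graded, both right-hand sides lie in $\mathcal C$ by induction. Split $p_{m+1}$ into blocks by means of $p_0$ and $1-p_0$. The second equation puts the diagonal blocks in $\mathcal C$. The first does the same for the other blocks, because $[E_V,-]$ is invertible on off-diagonal maps and preserves those that lie in $\mathcal C$.

We call a pair $(V,u)$ an \emph{atom}. Two atoms $(V,u)$ and $(W,v)$ are \emph{linked} if, for some embeddings of $F_V$ and $F_W$ over $\CC$ in a field $F$, there are flat series
$$
\Psi\in\Corr(V,W)\otimes F[[z]],\quad \Psi'\in\Corr(W,V)\otimes F[[z]]
$$
with $\Psi'\Psi=P_u$ and $\Psi\Psi'=P_v$. This is an equivalence relation, since two extensions of $F_W$ embed in a common one. An atom is \emph{horizontal} if $h^sP_u\neq0$. As correspondences commute with $h$, an atom linked to a horizontal atom is horizontal. Let $\At_S$ be the free abelian group on the classes of horizontal atoms, and let $a(V)\in\At_S$ be the sum of the horizontal atoms of $V$. If $V\to S$ is not surjective, then $h^s$ vanishes on $V$, and $a(V)=0$.

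Consider the blow-up $\varphi:\wt V\to V$ in a connected smooth subvariety $i:Z\to V$ of codimension $r\ge2$, with normal bundle $N$ and exceptional divisor $D$. Put $V_0=V$ and $V_1=\dots=V_{r-1}=Z$. The classical isomorphism $\bigoplus H^*(V_j)\cong H^*(\wt V)$ and its inverse have components in $\Corr$. Let $\Lambda=\CC(q^{1/(2r-2)})$, and express the Novikov monomials of $\wt V$ and $Z$ through those of $V$ by
\begin{equation}\label{nov}
Q_{\wt V}^{\beta}\mapsto Q^{\varphi_*\beta}q^{-D\cdot\beta},\qquad
Q_Z^{\beta}\mapsto Q^{i_*\beta}q^{-c_1(N)\cdot\beta/(r-1)}.
\end{equation}
For the moment allow all curve classes, and all cohomology classes as parameters. Iritani's theorem \cite[Theorems 1.1 and 5.18]{Ir1} gives elements $\sigma_j^\circ\in H^*(V_j)\otimes\Lambda$ and an invertible formal change of variables over $\Lambda[[Q]]$ between $\tau\in H^*(\wt V)$ and $y=(y_j)\in\bigoplus H^*(V_j)$, with $\tau=0$ at $Q=y=0$. It also gives an invertible element
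$$
\Psi\in\Hom\Big(H^*(\wt V),\bigoplus_j H^*(V_j)\Big)\otimes\Lambda[[Q,y]][[z]]
$$
which takes the quantum connection of $\wt V$ at $\tau$ to the sum of the quantum connections of the $V_j$ at $\sigma_j=\sigma_j^\circ+y_j$. We need two further facts from \cite[\S5.8]{Ir1}, which are reviewed in \cite[proofs of Proposition 8 and Lemma 10]{Ir2}.

\begin{itemize}
\item[(i)] One has $\sigma_j^\circ\in A(V_j)\otimes\Lambda$, and the component of $\sigma_j^\circ$ in $H^2$ is independent of $q$. The coefficients of $\Psi^\circ=\Psi|_{Q=y=0}$ are linear combinations of compositions of the classical isomorphism above, the maps $i^*$ and $i_*$, and products with algebraic classes.
\item[(ii)] Let $M=\bigoplus_j e^{-\sigma_j^\circ/z}M_{V_j}(\sigma_j)$, where $M_{V_j}$ is the fundamental solution given by the two-point descendant invariants with further insertions of $\sigma_j$. Then $M=1$ at $Q=y=0$, and $(\Psi^\circ)^{-1}M=M'\Psi^{-1}$, where $M'=1+O(z^{-1})$ and $M'(1)=1+\tau z^{-1}+O(z^{-2})$.
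\end{itemize}

Now set $Q^\beta=0$ whenever $h\cdot\beta>0$, identify numerically equivalent curve classes, and restrict each $y_j$ to $A(V_j)$. Let $B=\Lambda[[Q,y]]$ be the resulting domain. On each of the three varieties exactly the vertical curves survive, so the coefficients of $M$ lie in $\Corr$. So do those of $\Psi^\circ$, by (i), and those of its inverse, by the Cayley--Hamilton theorem. In the factorization
$$
(\Psi^\circ)^{-1}M\Psi^\circ=M'\cdot(\Psi^{-1}\Psi^\circ)
$$
all three series are congruent to $1$ modulo $(Q,y)$. Hence the two factors are computed from the left-hand side, order by order in $(Q,y)$, by taking products and separating negative from non-negative powers of $z$. It follows that $M'$, $\Psi^{-1}$ and $\Psi$ have coefficients in $\Corr$, and that $\tau$ takes values in $A(\wt V)$ (cf.\ \cite[Remark 12]{Ir2}). The differential of $y\mapsto\tau$ at $Q=y=0$ is still injective, and $\dim A(\wt V)=\sum\dim A(V_j)$. Therefore $\tau\in A(\wt V)$ is another system of coordinates in $B$.

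For $W=\wt V$ or $V_j$, let $\sigma$ stand for $\tau$ or $\sigma_j$ respectively. Define $R_W\to B$ by sending $t_i$ to the corresponding coordinate of $\sigma$, and $Q^\beta$ to $e^{\sigma\cdot\beta}$ times its image under \eqref{nov}. Here $\sigma\cdot\beta$ is the value on $\beta$ of the component in $H^2$. For $W=V_j$ the substitution converges, because finitely many $\beta$ have a given image in $V$ and their coefficients are polynomials. For $W=\wt V$ it converges, because in a homogeneous series $\beta$ is determined by $\varphi_*\beta$ and the monomial in $t$. The homomorphism is injective, since the exponentials $e^{\sigma\cdot\beta}$ are linearly independent. By the divisor equation it takes $\nabla_W$ to the quantum connection at $\sigma$ in the direction of $z$.

In this way $F_{\wt V}$ and all the $F_{V_j}$ embed in an algebraic closure of the fraction field of $B$, and $\Psi$ becomes a flat isomorphism. Let $y_{j,0}$ be the coordinate of $y_j$ along $1\in H^0(V_j)$. An eigenvalue of $E_{V_j}$ is the sum of $y_{j,0}$ and an element algebraic over the series that involve none of $y_{0,0},\dots,y_{r-1,0}$. So the spectra for different $j$ are disjoint. Consequently $\Psi$ matches the atoms of $\wt V$ bijectively with those of $V_0,\dots,V_{r-1}$, and matched atoms are linked. This gives
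\begin{equation}\label{bl}
a(\wt V)=a(V)+(r-1)\,a(Z).
\end{equation}

The formula for projective bundles follows. Let $N$ be any vector bundle of rank $r\ge2$ on an $S$-variety $Z$. Put $W=Z\times\PP^1\supset Z\times\{0\}=Z$, and embed $W$ as the zero section in the projective completion $U$ of the pull-back of $N$. The blow-up of $U$ in the ideal $I_ZI_W$ can be obtained by blowing up $Z$ and then the strict transform of $W$, which is isomorphic to $W$. It can also be obtained by blowing up $W$ and then the preimage $\PP(N)$ of $Z$, which has codimension two. Applying \eqref{bl} to both descriptions, we get $a(\PP(N))=r\,a(Z)$.

In particular $a(\wt V)-a(D)=a(V)-a(Z)$ and $a(V\times\PP^1)=2a(V)$. By Bittner's theorem \cite[\S5]{Bi}, the Grothendieck group of varieties over $S$ is generated by the $S$-varieties, subject to the relations $[\wt V]-[D]=[V]-[Z]$. So $a$ extends to this group, and $a(\LL x)=a(x)$. The group $K_0(\Var_{\kk})$ is its quotient by the classes of varieties lying over proper closed subsets of $S$. By resolution of singularities these are combinations of non-surjective $S$-varieties, on which $a$ vanishes. We have proved the following.

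\begin{proposition}\label{P1}
There is a homomorphism of groups $K_0(\Var_{\kk})/(\LL-1)\to\At_S$ which sends $[V_\eta]$ to $a(V)$ for every $S$-variety $V$.
\end{proposition}

Let now $X$ be a minimal $S$-variety. All the monomials in $E_X-t_0$ then have degree at most zero. Those of degree zero are the $Q^\beta$ with $c_1(X)\cdot\beta=0$. Their coefficients are given by $\langle c_1(X),\alpha,\gamma\rangle_{0,3,\beta}$, which vanishes for $\beta\ne0$ by the divisor equation. Hence
$$
E_X=t_0+c_1(X)+E_X^+,
$$
where $c_1(X)$ acts by the cup product and $E_X^+$ raises the cohomological degree by at least four. So $X$ has exactly one atom, and its projector is the identity. This atom is horizontal because $X\to S$ is surjective. Thus $a(X)$ is an element of the basis of $\At_S$.

Suppose that $a(X)=a(Y)$ for another minimal $S$-variety $Y$. Then there are mutually inverse flat series $\Psi$ and $\Psi'$ with coefficients in $\Corr\otimes F$. Since $E_Y\Psi(0)=\Psi(0)E_X$, the two variables $t_0$ have the same image in $F$, and they cancel from \eqref{flat}. If a linear map $b$ satisfies $\mu_Yb-b\mu_X=jb$, give $z^mb$ the weight $m+j$. The weights occurring in $\Psi$ are bounded below. Writing $\Psi_w$ for the component of weight $w$, we can put \eqref{flat} in the form
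$$
\sum_w w\Psi_w=z^{-1}\big(c_1(Y)\Psi-\Psi c_1(X)\big)+z^{-1}\big(E_Y^+\Psi-\Psi E_X^+\big).
$$
The first operation on the right preserves weights and is nilpotent. The second raises weights. So the lowest weight in $\Psi$ is an eigenvalue of a nilpotent operator, and must be zero. The same holds for $\Psi'$.

Therefore $\Psi(0)$ and $\Psi'(0)$ have only non-negative weights, and their components $b$ and $b'$ of weight zero are mutually inverse. As $b$ intertwines $\mu_X$ and $\mu_Y$, the varieties have the same dimension $n$, and $b$ preserves the cohomological degree. So $b$ is an $F$-linear combination of $n$-dimensional subvarieties of $X\times_SY$. The part of weight one in $E_Y\Psi(0)=\Psi(0)E_X$ says that $c_1(Y)b=bc_1(X)$.

The maps which are induced by rational $n$-cycles on $X\times_SY$ and commute with $c_1$ form a finite-dimensional $\QQ$-vector space. We have shown that the determinant is a non-zero polynomial on it. Hence some rational cycle $\Gamma$ induces an isomorphism. There is likewise a cycle $\Gamma'$ in the opposite direction. The inverse of $\Gamma'\Gamma$ on cohomology is a polynomial in $\Gamma'\Gamma$, so $\Gamma$ is invertible modulo homological equivalence. Combining this with Proposition \ref{P1} and the freeness of $\At_S$, we arrive at the main result.

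\begin{theorem}\label{T1}
Let $X\to S$ and $Y\to S$ be surjective morphisms from connected smooth complex projective varieties, with $K_X$ and $K_Y$ nef over $S$. Assume that
\begin{equation}\label{hyp}
m[X_\eta]\equiv m[Y_\eta]\quad\text{modulo }\LL-1\text{ in }K_0(\Var_{\CC(S)})\text{ for some }m\ge1.
\end{equation}
Then $X$ and $Y$ have the same dimension $n$, and a rational $n$-cycle on $X\times_SY$ gives an isomorphism of their homological motives, compatible with multiplication by $c_1$. In particular $H^j(X,\QQ)\cong H^j(Y,\QQ)$ as Hodge structures for all $j$.

More generally, the generic fibres of minimal $S$-varieties with pairwise non-isomorphic homological motives are linearly independent over $\mathbb Z$ in $K_0(\Var_{\CC(S)})/(\LL-1)$.
\end{theorem}

If the Chow motives of $X$ and $Y$ are finite-dimensional, the same cycle is an isomorphism of Chow motives, by Kimura's nilpotence theorem \cite{Ki}. When both generic fibres are $\operatorname{Spec}\kk$, the equality of Hodge numbers is the Batyrev--Kontsevich theorem for two minimal resolutions of $S$.

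Neither hypothesis is a formality. Blowing up a point in a closed fibre shows that nefness is needed. Nor can \eqref{hyp} be replaced by an isomorphism between the rational Chow motives of the generic fibres. Indeed, let $A$ be an abelian surface, $C$ an elliptic curve and $S=A/\pm1$. Let $X$ be the quotient of $A\times C$ by the involution acting as $-1$ on $A$ and as a translation of order two on $C$. Let $Y$ be the product of $C$ with the Kummer surface of $A$. Both canonical classes are trivial, and $Y_\eta$ is the Jacobian of $X_\eta$. But $b_2(X)=7$ and $b_2(Y)=23$.

We turn to the individual fibres. Keep the assumptions of Theorem \ref{T1}, call the two morphisms $f$ and $g$, and assume that $s\ge1$ and that $h$ is very ample. By the decomposition theorem \cite{BBD}, the complexes $\bR f_*\QQ$ and $\bR g_*\QQ$ are sums of shifts of pairwise non-isomorphic simple perverse sheaves $G_1,\dots,G_l$. Some $G_i$ may have no global cohomology, so we pass to a cover. Let $\pi:S'\to S$ be the double cover branched along a general divisor $T\in|2dh|$, with $d$ large. By Bertini's theorem $X'=X\times_SS'$ and $Y'=Y\times_SS'$ are smooth and connected. Their canonical classes are the pull-backs of $K_X+dh$ and $K_Y+dh$. So they are minimal $S'$-varieties, and they satisfy \eqref{hyp}.

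If $G_i$ is supported at a point, then $\pi^*G_i$ is a sum of two skyscrapers. Suppose that its support has dimension $\delta>0$. We have $\pi_*\pi^*G_i=G_i\oplus G_i^-$, where $G_i^-$ is obtained by twisting with the sign local system on the affine open set $S\setminus T$ and extending by zero. The sheaf $G_i^-$ is perverse, and it is semisimple by the decomposition theorem for $X'\to S$ or $Y'\to S$. It is simple on $S\setminus T$ and has zero stalks on $T$, so it is simple. It is not among $G_1,\dots,G_l$, since each of these with positive-dimensional support has a non-zero stalk on $T$. Hence $\pi^*G_i$ is perverse and $\Hom(\pi^*G_j,\pi^*G_i)=\Hom(G_j,G_i)$. These $\pi^*G_i$ are therefore indecomposable and pairwise non-isomorphic.

They also have non-zero cohomology. Their Euler characteristics are
$$
\chi(S',\pi^*G_i)=2\chi(S,G_i)-\chi(T,G_i|_T),
$$
and the last term is a polynomial in $d$ of degree exactly $\delta$. To see this, write the constructible function $x\mapsto\chi((G_i)_x)$ as a combination of direct images of constant functions on resolutions $W$ of subvarieties of the support. The support itself occurs with a non-zero coefficient, and the other $W$ have smaller dimension. The preimage of $T$ in $W$ has Euler characteristic $\int_Wc(W)\cdot2dh/(1+2dh)$.

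Apply Theorem \ref{T1} over $S'$. The cycles $\Gamma$ and $\Gamma'$ lie on the fibre product, so their actions on cohomology come from morphisms $\gamma:\pi^*\bR f_*\QQ\to\pi^*\bR g_*\QQ$ and $\gamma'$ in the opposite direction \cite[\S2]{CH}. By Fitting's lemma $\pi^*\bR f_*\QQ$ splits into a part where $\gamma'\gamma$ is invertible and a part where it is nilpotent. The second part has no global cohomology, so by the preceding paragraphs it is zero. The same applies to $\gamma\gamma'$, and $\gamma$ is an isomorphism. By the Krull--Schmidt theorem every shift of every $G_i$ has the same multiplicity in $\bR f_*\QQ$ and $\bR g_*\QQ$. Since the case $s=0$ is contained in Theorem \ref{T1}, this proves

\begin{theorem}\label{T2}
Under the assumptions of Theorem \ref{T1} one has $\bR f_*\QQ_X\cong\bR g_*\QQ_Y$. In particular, the fibres of $X$ and $Y$ over any closed point of $S$ have the same Betti numbers.
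\end{theorem}

Let us return to derived categories. An equivalence $\db{X}\simeq\db{Y}$ identifies the canonical rings of $X$ and $Y$, and also the anticanonical rings \cite[\S2.1]{Or2}. Suppose that $K_X$ and $K_Y$, or $-K_X$ and $-K_Y$, are semiample. Then $X$ and $Y$ map onto the projective spectrum $S$ of the common ring, and their canonical classes are numerically trivial on the fibres. So they are minimal $S$-varieties, and we get

\begin{corollary}
Let $X$ and $Y$ be derived equivalent smooth complex projective varieties with semiample canonical (or anticanonical) classes. If the generic fibres of their canonical (anticanonical) fibrations satisfy \eqref{hyp}, then Orlov's conjecture holds for $X$ and $Y$ modulo homological equivalence, and $h^{p,q}(X)=h^{p,q}(Y)$ for all $p,q$.
\end{corollary}

For two standard constructions, \eqref{hyp} holds over any $\kk$ by the double counts of \cite{KR} and \cite{Bo}, which become very short modulo $\LL-1$. In the first, a variety $Z$ is the projectivization of vector bundles of the same rank $r$ over two bases $B_1$ and $B_2$, and $H\subset Z$ is a divisor of degree one on the fibres of both projections. Let $X_i\subset B_i$ be the locus of points whose fibre lies in $H$, and call $(X_1,X_2)$ a \emph{roof pair}. Then
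$$
r[B_1]\equiv[Z]\equiv r[B_2],\qquad (r-1)[B_1]+[X_1]\equiv[H]\equiv(r-1)[B_2]+[X_2],
$$
so $r[X_1]\equiv r[X_2]$. The flag varieties $\operatorname{Fl}(n,n+1;2n+1)$ give Calabi--Yau pairs of dimension $n^2-1$ in this way \cite{Ra2}. Derived equivalent fibrations in roof pairs are constructed in \cite{Ra1}.

In the second, $\Pi\cong\PP^6$ is a linear system of skew forms on $\kk^7$ containing no form of rank two. Let $X_1\subset\Gr(2,7)$ consist of the planes isotropic for all these forms, and let $X_2\subset\Pi$ consist of the forms of rank four. For general $\Pi$ this \emph{Pfaffian--Grassmannian pair} is a pair of derived equivalent, non-birational Calabi--Yau threefolds \cite{BC}. Count the triples $(\omega,\ell,P)$, where $\omega\in\Pi$, the plane $P$ is isotropic for $\omega$, and $\ell\subset P$ is a line. Choosing $P$ first gives $2(21\cdot6+[X_1])$ modulo $\LL-1$. Choosing $(\omega,\ell)$ first leaves a $\PP^4$ of planes, or a $\PP^5$ when $\ell\subset\ker\omega$, and gives $49\cdot5+7+2[X_2]$. So $2[X_1]\equiv2[X_2]$. Hence we have

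\begin{corollary}
Let $X$ and $Y$ be minimal $S$-varieties whose generic fibres form a roof pair or a Pfaffian--Grassmannian pair over $\CC(S)$. Then $X$ and $Y$ have isomorphic homological motives, and their fibres over each point of $S$ have the same Betti numbers.
\end{corollary}

Here $S$ may be singular and of any dimension, the fibrations need not be flat, and the construction of the pair need not extend over the discriminant.

The functor enters the above only through the choice of $S$. Derived equivalence does not imply L-equivalence \cite{Ef}, and we do not know whether it implies the weaker relation \eqref{hyp} for the generic fibres. If it does, then Orlov's conjecture holds modulo homological equivalence for all pairs of varieties with semiample canonical or anticanonical classes.

\end{document}
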